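\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hq}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\D}{\mathcal D}
\newcommand{\Hs}{\mathcal H}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Hess}{Hess}

\title[Optimal symmetric sphere eversions]{Optimal sphere eversions with cyclic, dihedral and Platonic symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{sphere eversion, Willmore energy, Boy surface, minimal surfaces, Dirac operator}

\begin{document}
\begin{abstract}
Symmetric sphere eversions of low bending energy have been computed numerically, but their existence and optimality have not been proved.
We find the least Willmore energy needed to evert the sphere while keeping a finite rotation group $G$. For an $n$-fold axis in $\R^3$ it is $8\pi n$. For a dihedral or Platonic group, in $\R^3\cup\{\infty\}$, it is $4\pi|G|$, which is $240\pi$ for the icosahedron. The optimal eversions pass through explicit inverted minimal surfaces.
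\end{abstract}
\maketitle

\section{Introduction}

An eversion is a path of smooth immersions $f_t$ of $S^2$, continuous in the $C^\infty$ topology, from the inclusion $e(x)=x$ to $-e$. Smale \cite{smale} showed that eversions exist. Many explicit ones keep a rotational symmetry. The formulas of A.~and W.~Bednorz \cite{bb} give an eversion with an $n$-fold axis for each $n\geq2$. Their central stage, a family of ruled surfaces reaching infinity, even has dihedral symmetry. It is natural to ask which eversion is the best one for a given symmetry.

The standard measure is the Willmore energy $W=\int H^2dA$, which equals $4\pi$ for a round sphere. Every eversion has a quadruple point \cite{mb} and therefore reaches $W\geq16\pi$ \cite{ly}. Kusner \cite{kus} found, among Bryant's critical points of $W$ \cite{bry}, halfway models with an $n$-fold axis and energy $8\pi n$. They are a Morin surface for $n=2$ and a doubly covered Boy surface for $n=3$. Numerical descent from these surfaces produced the \emph{minimax eversions} \cite{fsk,fsh,sul}. Later work developed a min-max theory \cite{riv}, computed Morse indices \cite{hm,hkm} and described the energy landscape up to $12\pi$ \cite{ms}. It left open whether one can descend from any of these halfway models to a round sphere. For $n=2$ this is the content of Kusner's $16\pi$ conjecture, see \cite[Section 1.6]{ms}. For $n>2$ a matching lower bound is missing too, because generic homotopies have no points of multiplicity above four. For the Platonic groups we know of no earlier candidate.

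Here we solve the problem for all finite rotation groups. Let $G\subset SO(3)$ be finite and nontrivial. An eversion is \emph{symmetric} if every $f_t$ commutes with $G$. Since $W$ is M\"obius invariant, it is also defined for immersions into $S^3=\R^3\cup\{\infty\}$. For cyclic $G$ the problem in $S^3$ is trivial, as a round sphere can slide along the axis through $\infty$. For the other groups it is not.

\begin{theorem}\label{main}
\textup{(a)} Let $G$ be cyclic of order $n\geq2$. Every symmetric eversion in $\R^3$ has $\max_tW(f_t)\geq8\pi n$, and there is one with equality.

\textup{(b)} Let $G$ be dihedral, tetrahedral, octahedral or icosahedral. Every symmetric eversion in $S^3$ has $\max_tW(f_t)\geq4\pi|G|$, and there is one with equality.
\end{theorem}

The case $n=2$ of (a) contains the $16\pi$ conjecture.

The plan is as follows. We encode spheres by potentials of the Dirac operator. We then show that a symmetric eversion forces a linear equation to acquire an extra solution, whose energy cost is known exactly. For the converse we descend from a minimal surface, using monotonicity of eigenvalues in place of a gradient flow. We apply this first to Kusner's surfaces and then to a family with dihedral and Platonic symmetry. The longer verifications are collected in the Appendices.

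\section{Spheres as potentials}

We identify $\R^3$ with the imaginary quaternions and write $\langle a,b\rangle=\re(\bar ab)$. The group $G$ acts by conjugation with a group $\Gamma$ of unit quaternions. A map $h:S^2\to\Hq$ is \emph{symmetric} if $h(\gamma x\gamma^{-1})=\gamma h(x)\gamma^{-1}$ for all $\gamma\in\Gamma$. The quaternions commuting with $\Gamma$ form a field $\F$, which is $\C$ for cyclic $G$ and $\R$ otherwise.

An \emph{axis point} is a point of $S^2$ whose stabilizer in $G$ has order $p\geq2$. There are two of them if $G$ is cyclic and $|G|+2$ otherwise, and $\sum(p-1)=2|G|-2$. So the energy in Theorem \ref{main} is in all cases
\begin{equation}\label{E}
E=4\pi m,\qquad m=4+\sum_{\text{axis points}}(p-2).
\end{equation}

We use the spinor description of surfaces \cite{kpp,tai,cps}. Let $e_1,e_2$ be an orthonormal tangent frame at $x\in S^2$ with $e_1e_2=x$, and let $\partial_1,\partial_2$ be the corresponding derivatives. The Dirac operator of the round sphere acts on maps $\lambda:S^2\to\Hq$ by
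\[
\D\lambda=\lambda+e_2\partial_1\lambda-e_1\partial_2\lambda .
\]
It is self-adjoint and anticommutes with left multiplication by $x$. Its eigenvalues are the nonzero integers, and the eigenspaces for $1$ and $-1$ are $\Hq$ and $x\Hq$.

Every conformal immersion $f:S^2\to\R^3$ satisfies $df=\bar\lambda\,de\,\lambda$ for a \emph{spinor} $\lambda$ without zeros, unique up to sign. Conversely, $\bar\lambda\,de\,\lambda$ is closed exactly when
\begin{equation}\label{dirac}
\D\lambda=U\lambda
\end{equation}
for a real \emph{potential} $U$. The normal of $f$ is $N=\lambda^{-1}x\lambda$, and
\[
U=H|\lambda|^2,\qquad W(f)=\int U^2,
\]
with integrals taken over the unit sphere. By the product rule, $\lambda h$ is another solution of \eqref{dirac} if and only if
\begin{equation}\label{anti}
\partial_2h=-N\partial_1h .
\end{equation}
The spheres $e$ and $-e$ have $(\lambda,U)=(1,1)$ and $(x,-1)$.

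For symmetric $f$ we have $\lambda(\gamma x\gamma^{-1})=\pm\gamma\lambda(x)\gamma^{-1}$, with signs that are constant under symmetric deformations. A symmetric $\lambda$ gives a symmetric $f$, unique up to translation along the axis when $G$ is cyclic.

Let $\Hs$ be the space of symmetric $L^2$ spinors. It is a right vector space over $\F$, and we count its dimensions over $\F$. From now on potentials are bounded and $G$-invariant. We list the eigenvalues of $\D-U$ on $\Hs$, with multiplicity, as
\[
\dots\leq\mu_0(U)\leq\mu_1(U)\leq\mu_2(U)\leq\dots,
\]
fixing the numbering by continuity and $\mu_0(0)=-1$, $\mu_1(0)=1$. Each $\mu_j$ is continuous in the supremum norm and nonincreasing in $U$. Multiplication by $x$ gives
\begin{equation}\label{flip}
\mu_j(-U)=-\mu_{1-j}(U).
\end{equation}
Thus $\mu_1$ vanishes for $e$, while $\mu_0$ vanishes for $-e$.

An immersion $f:S^2\to\Hq$ also has a \emph{left normal} $N:S^2\to S^2$. It is defined by $\partial_2f=N\partial_1f$ in oriented conformal coordinates of the induced metric. The next lemma is a symmetric version of the Pl\"ucker inequality of Ferus, Leschke, Pedit and Pinkall \cite{flpp}. We need it for discontinuous potentials, so Appendix \ref{A} contains a proof.

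\begin{lemma}\label{plu}
Let $K$ be the kernel of $\D-U$ on $\Hs$.

\textup{(a)} If a nonzero element of $K$ has $r$ zeros, then $\int U^2\geq4\pi(1+r)$.

\textup{(b)} If $\dim K\geq2$, then $\int U^2\geq E$. The inequality is strict if $\dim K\geq3$.

\textup{(c)} Let $f:S^2\to\Hq$ be a symmetric immersion whose left normal $N$ has degree $1$ and fixes the axis points. If \eqref{anti} has a nonconstant symmetric solution, then $W(f)\geq E$.
\end{lemma}

\section{Lower bounds}

Let $G$ be cyclic and let $f_t$ be a symmetric eversion in $\R^3$. Uniformize the induced metrics by diffeomorphisms fixing the two axis points and one more point. These depend continuously on $t$ \cite{es}, commute with $G$, and equal the identity at both ends. So we may assume that $f_t$ is conformal. Its spinor is symmetric at $t=0$, hence for all $t$. If $W(f_t)<E$ throughout, then by Lemma \ref{plu}(b) exactly one $\mu_j(U_t)$ vanishes at each time. The number $j$ is then constant. But it equals $1$ at the start and $0$ at the end. This proves the lower bound in (a).

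For (b) we need an argument that ignores the point $\infty$. The map $y\mapsto(1+y)(1-y)^{-1}$ identifies $\R^3\cup\{\infty\}$ with the unit quaternions. It commutes with $G$, fixes $S^2$ and preserves $W$. So let $f_t:S^2\to\Hq$ be a symmetric eversion, with induced complex structure $J_t$ and left normal $N_t$. At both ends $J_t$ is standard and $N_t=e$. By continuity, $N_t$ always has degree $1$ and fixes the axis points.

Consider the operators
\[
L_tg=dg+N_t\,dg\circ J_t .
\]
They map symmetric functions $g:S^2\to\Hq$ to symmetric $1$-forms $\alpha$ with $\alpha\circ J_t=-N_t\alpha$. They form a \emph{loop} of Fredholm operators, and $L_t1=L_tf_t=0$.

Suppose that $W(f_t)<E$ for all $t$. We first show that $L_t$ is onto. The form $L_tg/2$ is the pointwise orthogonal projection of $dg$ to the target bundle. A form $\alpha$ orthogonal to the image is therefore orthogonal to $dg$ for all symmetric $g$, and by averaging for all $g$. Hence $\alpha\circ J_t=dh$, where $h$ can be taken symmetric. This $h$ solves \eqref{anti}, so $\alpha=0$ by Lemma \ref{plu}(c).

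Multiplication by $N_t$ makes $S^2\times\Hq$ a complex vector bundle. At $t=0$ the operator $L_0$ is complex linear, and the bundle is the sum of two holomorphic line bundles of degree $1$. Its holomorphic sections are thus $\Hq+x\Hq$, and the symmetric ones are $\R+\R x$. So the real index is $2$, and $1,f_t$ is a basis of $\ker L_t$ for every $t$.

Along the loop this basis changes from $(1,x)$ to $(1,-x)$. Hence the determinant line bundle of the loop is not orientable. However, $L_t$ differs from its complex linear part by an operator of order zero. The loop is therefore homotopic to a loop of complex linear Fredholm operators, whose determinant line is orientable. (This is the usual orientation argument for Cauchy--Riemann operators \cite[Appendix A]{mcs}.) The contradiction proves the lower bound in (b).

\section{Descending from a minimal surface}

Below the level $E$ we can deform potentials freely. Let $\mathcal O$ be the set of continuous potentials with $\mu_1(U)\leq0$ and $\int U^2<E$. We write $U=U_+-U_-$ with $U_\pm=\max(\pm U,0)$.

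\begin{lemma}\label{conn}
Take two conformal immersions with symmetric spinors, with $\mu_1=0$ and $W<E$. If their potentials are joined by a path in $\mathcal O$, then the immersions are joined by a symmetric regular homotopy in $\R^3$ with $W<E$.
\end{lemma}

\begin{proof}
For $U\in\mathcal O$ the function $s\mapsto\mu_1(sU_+-U_-)$ is positive at $s=0$ and nonpositive at $s=1$. It is strictly decreasing, because an eigenspinor cannot vanish on an open set. So it has a unique zero $s(U)\in(0,1]$, depending continuously on $U$. Replace $U$ by $s(U)U_+-U_-$ along the path. This fixes the endpoints, does not raise $\int U^2$, and makes $\mu_1=0$.

Now approximate the path by a smooth path of smooth potentials with the same endpoints, adding small constants to restore $\mu_1=0$. By Lemma \ref{plu}(b) the kernels form a line bundle over the path. After a further small perturbation its nonzero elements have no zeros (Appendix \ref{B}), so they integrate to immersions. The spinors can be matched at both ends, since $(\F\setminus0)/\pm1$ is connected.
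\end{proof}

Call $X=\re\Phi$ \emph{admissible} if $\Phi:S^2\to\C^3$ is a meromorphic immersion commuting with $G$, with $\Phi'\cdot\Phi'=0$ and exactly $m$ poles, all simple, and if the spinor $\psi$ of $X$ is symmetric. Then $X$ is a minimal surface with $m$ planar ends, and $\D\psi=0$. The inversion $f=X^{-1}=-X/|X|^2$ is a smooth immersion of the whole sphere into $S^3$ \cite{bry}.

Let $\nu$ be the normal of $X$. Away from the zeros of $X$, the spinor of $f$ is $\lambda=\psi X^{-1}$, and the product rule gives its potential
\begin{equation}\label{pot}
U=-2|\lambda|^2\langle X,\nu\rangle .
\end{equation}
Since $\Delta\log|X|^2=U^2$ away from ends and zeros,
\begin{equation}\label{en}
\int U^2=E-4\pi\,\#X^{-1}(0).
\end{equation}

Let $X^*$ be the symmetric conjugate surface with $dX^*=dX\,\nu$, and put
\[
h=X\nu-X^* .
\]
The leading terms cancel at each end, so $h$ is bounded. We have $dh=X\,d\nu\not\equiv0$, and minimality means $\partial_2\nu=-\nu\partial_1\nu$. Since $N=X\nu X^{-1}$, the map $h$ solves \eqref{anti}. Therefore $\varphi=\lambda h$ solves \eqref{dirac}. Being bounded near the ends, it is smooth there. (For such extra solutions on Willmore spheres see \cite{bp}.) Equation \eqref{pot} now reads
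\begin{equation}\label{prod}
U=2\langle\lambda,\varphi\rangle .
\end{equation}

We also note that $\sigma=\langle X,\nu\rangle=-\re h$ \emph{changes sign}. Indeed, it is smooth on $S^2$ and solves the Jacobi equation $\Delta\sigma+|d\nu|^2\sigma=0$, so $\int|d\nu|^2\sigma=0$. And $\sigma\equiv0$ would force $X=0$ wherever $d\nu\neq0$.

Suppose now that $X$ has no zeros. Then $W(f)=E$, and by Lemma \ref{plu}(b) the kernel is spanned by $\lambda$ and $\varphi$. Define the integer $k=k(X)$ by
\[
\mu_k(U)=\mu_{k+1}(U)=0 .
\]
The surface $-X$ is admissible with spinor $x\psi$, and $k(-X)=-k(X)$ by \eqref{flip}.

\begin{proposition}\label{desc}
Let $X$ be admissible, without zeros, and with $k\in\{0,1\}$. Suppose that a continuous potential $P\geq0$ satisfies
\begin{equation}\label{cond}
\mu_1(P)\leq0,\qquad\int\max(U,P)^2<E,\qquad\int\max(P,1)^2<E .
\end{equation}
Then $X^{-1}$ is joined to $e$ by a symmetric regular homotopy in $\R^3$ with $W\leq E$.
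\end{proposition}

\begin{proof}
Put $s=1$ if $k=1$ and $s=-1$ if $k=0$. Move the spinor linearly from $\lambda$ to $\lambda'=\lambda-s\varepsilon\varphi$. For small $\varepsilon>0$ no zeros appear, and the potential does not change. By Appendix \ref{B} there is a smooth invariant function $u$ with
\[
\int u\,|\lambda'a+\varphi b|^2=-s|b|^2\qquad(a,b\in\F).
\]
Then \eqref{prod} gives $\int uU=-2\varepsilon$.

By analytic perturbation theory \cite[Chapter VII]{kato}, the double zero eigenvalue of $\D-U-tu$ splits into analytic branches with slopes $0$ and $s$. The first has an analytic eigenspinor starting at $\lambda'$. By the choice of $s$, for small $t>0$ this branch is $\mu_1$. So $V_t=U+tu+\mu_1(U+tu)$ satisfies
\[
\mu_1(V_t)=0,\qquad\int V_t^2=E-4\varepsilon t+O(t^2).
\]
We have thus reached an immersion with $W<E$ whose potential $V$ is as close to $U$ as we like.

Now connect the potentials
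\[
V,\quad V_+,\quad\max(V,P),\quad P,\quad\max(P,1),\quad1
\]
by straight segments. All six have $\int U^2<E$, and so do the segments, by convexity. Each segment lies above one of $V$, $P$ and $1$, so $\mu_1\leq0$ on it. Lemma \ref{conn} finishes the proof.
\end{proof}

\section{Cyclic eversion}

Write $\R^3=\C\times\R$, and let $z$ be the stereographic coordinate vanishing at the north pole. Put $s=\sqrt{2n-1}$ and
\[
Q=z^{2n}+\frac{2s}{n-1}z^n-1,\qquad A=\frac{z^{2n-1}}Q,\quad B=\frac zQ,\quad C=\frac{n-1}{n}\,\frac{z^{2n}+1}Q .
\]
Kusner's surface \cite{kus}, translated along its axis, is
\[
X=(B+\bar A,\ c+\operatorname{Im}C)=\re\,(A+B,\ i(A-B),\ c-iC),\qquad c\in\R .
\]
Differentiation gives
\[
A'=-\frac{z^{2n-2}(z^n-s)^2}{Q^2},\qquad B'=-\frac{(sz^n+1)^2}{Q^2},\qquad C'^2=4A'B' .
\]
So $X$ is an unbranched minimal surface with $2n$ planar ends, and it commutes with $G$. At $z=0$ its differential is a multiple of a rotation about the axis. Hence $\psi(0)\in\F$, the spinor is symmetric, and $X$ is admissible.

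The surface can meet the axis only where $|A|=|B|$, that is, for $|z|\in\{0,1,\infty\}$. There are no ends there. We can therefore fix $c$ so large that $X$ has no zeros.

Let $\omega=e^{i\pi/n}$ and $S(z)=\omega/\bar z$. Under $S$ we have $A\mapsto-\bar\omega\bar B$, $B\mapsto-\omega\bar A$ and $C\mapsto-\bar C$. So $X\circ S$ is $X$ rotated about the axis by $-\omega$. Since $S$ is an isometry reversing orientation, \eqref{pot} gives
\[
U\circ S=-U .
\]
The map $S$ is a rotation about the axis composed with $x\mapsto-x$. Both act on $\Hs$ and commute with $\D$, so $\mu_j(U\circ S)=\mu_j(U)$. With \eqref{flip} this gives $k=-k$, hence $k=0$.

Moreover $\int U_+^2=E/2=4\pi n$. Therefore
\[
\int\max(U,1)^2\leq4\pi(n+1)<8\pi n,
\]
and \eqref{cond} holds with $P=1$. The same is true for $-X$. By Proposition \ref{desc}, both $X^{-1}$ and $-X^{-1}$ are joined to $e$ with $W\leq E$. So $X^{-1}$ is joined to both $e$ and $-e$, which completes part (a).

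\section{Dihedral and Platonic eversion}

Let $G$ be noncyclic, so that $m=|G|$. In place of a halfway model we use the associate family of a minimal surface, which leads from $X$ to $-X$.

Identify $S^2$ with $\C P^1$, and $\C^3$ with the quadratic forms on $\C^2$, equivariantly for $SU(2)$. The axis points form three orbits $O_j$, with stabilizers of orders $p_j$. Let $F_j$ be a binary form with simple zeros on $O_j$. By Klein \cite{klein}, the forms $T_j=F_j^{p_j}$ have degree $m$ and can be scaled so that
\[
T_1+T_2+T_3=0 .
\]
The group $\Gamma$ multiplies all members of their pencil by one character. A member not proportional to any $T_j$ has simple zeros along a free orbit. The Jacobian of two independent members is a constant times $\prod F_j^{p_j-1}$.

Put $w_j=1/p_j-1/m>0$ and $w=\sum w_j=1-1/m$. The matrix $(\delta_{jk}w/w_j-1)$ is positive semidefinite, with kernel spanned by $(w_j)$. So there are $a_j\in\C$ with
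\begin{equation}\label{gram}
\re(a_j\bar a_k)=\delta_{jk}\,w/w_j-1,\qquad\sum w_ja_j=0 .
\end{equation}
Consider the covectors $u=\sum a_j\,dT_j$ and $v=\sum\bar a_j\,dT_j$ at the point $(1,z)$. With primes denoting $d/dz$, define
\begin{equation}\label{phi}
\Phi=\frac{uv'-u'v}{\det(u,u')},\qquad X_\theta=\re(e^{i\theta}\Phi).
\end{equation}
This is an instance of Bryant's passage from contact curves to null curves \cite{bry2}.

\begin{proposition}\label{plat}
Every $X_\theta$ is admissible. On $O_j$ we have $\Phi(x)=h_jx$ for nonzero constants $h_j\in\C$, and no ratio of two of them is real.
\end{proposition}

The proof is in Appendix \ref{C}. The immersions $f_\theta=X_\theta^{-1}$ form a symmetric regular homotopy in $S^3$ with $W=E$ and $f_{\theta+\pi}=-f_\theta$. \emph{It therefore suffices to join one $f_\theta$ to $e$ with $W\leq E$.}

The surface $X_\theta$ cannot vanish on a free orbit, for then \eqref{en} would give $\langle X_\theta,\nu\rangle\equiv0$. So it has zeros for exactly six values of $\theta$ modulo $2\pi$, each time on a single orbit $O_j$. These values cut the circle into arcs on which $k(\theta)=k(X_\theta)$ is constant. Let $U_\theta$ be the potential \eqref{pot}.

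Let $\theta_0$ be one of the six values and $O=O_j$ its orbit. Use a stereographic coordinate $z$ centered at $o\in O$, and put $d=\re(e^{i\theta}h_j)$. Rotational symmetry and Appendix \ref{C} give $\nu(o)=o$. Uniformly in $\theta$,
\[
\langle X_\theta,\nu\rangle=d+O(|z|^2),\qquad|X_\theta|^2=d^2+\kappa^2|z|^2\big(1+O(|z|+|d|)\big),
\]
where $\kappa>0$ is a constant. With $\delta=|d|/\kappa$, equation \eqref{pot} becomes
\begin{equation}\label{split}
U_\theta=V_\theta\pm B_\delta,\qquad B_\delta=\sum_{o\in O}\frac{\delta(1+|z|^2)}{\delta^2+|z|^2}.
\end{equation}
The sign is that of $-d$, so it changes at $\theta_0$. The remainders $V_\theta$ are uniformly bounded and tend to $U_{\theta_0}$ pointwise off $O$, hence in $L^2$. Each summand of $B_\delta$ is the potential of a round sphere with a concentrated parametrization. In particular $\int B_\delta^2\to4\pi|O|$ and $\int B_\delta\to0$ as $\delta\to0$. The following is proved in Appendix \ref{Dd}.

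\begin{lemma}\label{bub}
Let $V_\delta$ be uniformly bounded potentials converging in $L^2$ to $V$, where $\mu_a(V)<0<\mu_{a+1}(V)$. Fix $c\in(1,2)$. Then for small $\delta$
\[
\mu_a(V_\delta)<0<\mu_{a+1}(V_\delta),\qquad\mu_{a+2}(V_\delta+cB_\delta)<0<\mu_{a+3}(V_\delta+cB_\delta).
\]
\end{lemma}

Define $a\leq b$ by requiring that $\mu_j(U_{\theta_0})$ is negative exactly for $j\leq a$ and positive exactly for $j>b$. Since $\int U_{\theta_0}^2=E-4\pi|O|$, Lemma \ref{plu}(b) gives $b\leq a+1$. On the side of $\theta_0$ with the sign $+$ in \eqref{split} we have
\[
V_\theta-\eta\leq U_\theta\leq V_\theta+\eta+\tfrac32B_\delta .
\]
Apply Lemma \ref{bub} to $V=U_{\theta_0}\mp\eta$ with a small $\eta>0$. It gives $\mu_a(U_\theta)<0<\mu_{b+3}(U_\theta)$, that is, $a+1\leq k\leq b+1$. On the other side, the same argument for $-U_\theta$ gives $a-1\leq k\leq b-1$.

So $k(\theta)$ jumps by at most $3$. As $k(\theta+\pi)=-k(\theta)$, it cannot avoid $\{-1,0,1\}$, and there is an arc with $k\in\{0,1\}$. Take $\theta$ in this arc, close to an endpoint $\theta_0$. It remains to find $P$ for \eqref{cond}.

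If the sign in \eqref{split} is $-$, take $P=1$. Then $|O|\geq2$ gives
\[
\int\max(U_\theta,1)^2\leq\int V_\theta^2+4\pi\longrightarrow E-4\pi|O|+4\pi<E .
\]

If the sign is $+$, take $P=cB_\delta$ with $c>1$ close to $1$. Lemma \ref{bub} with $V=0$ gives $\mu_1(P)<0$. Next, $\max(U_\theta,P)\leq(V_\theta)_++cB_\delta$, so
\[
\limsup_{\theta\to\theta_0}\int\max(U_\theta,P)^2\leq E-\int(U_{\theta_0})_-^2+4\pi(c^2-1)|O| .
\]
This is less than $E$ for $c$ close to $1$, because $\langle X_{\theta_0},\nu\rangle$ changes sign. Finally $\int\max(P,1)^2\leq4\pi(c^2|O|+1)+o(1)<E$, since $|O|\leq m/2$ and $m\geq4$.

In both cases Proposition \ref{desc} joins $f_\theta$ to $e$. This completes the proof of Theorem \ref{main}.

\section{Summary}

We have determined the least energy of a symmetric eversion for every nontrivial finite rotation group, see Table \ref{tab}.

\begin{table}[ht]
\begin{tabular}{|c|c|c|c|c|}
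\hline
group&order&space&planar ends&energy\\
\hline
cyclic&$n$&$\R^3$&$2n$&$8\pi n$\\
dihedral&$2n$&$S^3$&$2n$&$8\pi n$\\
tetrahedral&$12$&$S^3$&$12$&$48\pi$\\
octahedral&$24$&$S^3$&$24$&$96\pi$\\
icosahedral&$60$&$S^3$&$60$&$240\pi$\\
\hline
\end{tabular}
\caption{Optimal symmetric eversions and the number of ends of the minimal surface used.}\label{tab}
\end{table}

No other closed subgroup of $O(3)$ can be kept by an eversion in $\R^3$. An infinite one contains arbitrarily large cyclic rotation groups, and is excluded by Theorem \ref{main}(a). For an improper element $g(x)=-\gamma x\gamma^{-1}$, lift the rotational part of $df_t$, completed by the normal, to a unit spinor. Then $\lambda(gx)=\pm\gamma\lambda(x)\gamma^{-1}$ with a constant sign. But the sign is $+$ for $e$ and $-$ for $-e$.

Two questions remain. Our dihedral and Platonic eversions cross $\infty$ three times, and for such eversions confined to $\R^3$ we obtain only the lower bound. Also, our descent is not the Willmore flow, so we do not prove convergence of the flows simulated in \cite{fsk,fsh}.

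\appendix

\section{Energy of an extra solution}\label{A}

We prove Lemma \ref{plu}. Fix $q>4$, and let $\partial_1,\partial_2$ refer to a conformal coordinate $\zeta=\zeta_1+i\zeta_2$. We use Carleman's similarity principle \cite[Section 2.3]{mcs}. Let $v\in W^{1,q}$ take values in $\C^2$ and solve $\bar\partial v=Av$, with $A\in L^q$ real linear. Then near $0$ either $v\equiv0$, or $v=\zeta^ns$ with $s\in W^{1,q}$ and $s(0)\neq0$.

For $M\in W^{1,q}(S^2,S^2)$ put
\[
W_\pm(M)=\frac14\int|\partial_2M\pm M\partial_1M|^2\,d\zeta_1d\zeta_2 .
\]
Then $W_+(M)-W_-(M)=4\pi\deg M$ and $W_+(-M)=W_-(M)$.

Let $h\in W^{1,q}(S^2,\Hq)$ be nonconstant with $\partial_2h=M\partial_1h$. Then
\[
\Delta h=(\partial_2M+M\partial_1M)\partial_1h,
\]
so $h\in W^{2,q}$. In particular, an immersion with left normal $M$ has $W=W_+(M)$.

Write $M=a^{-1}ia$ locally. The similarity principle gives $a\,\partial_1h=\zeta^ns$. So $dh$ has finitely many zeros, say $b$ with multiplicity. Also $R=(\partial_1h)^{-1}M\partial_1h=s^{-1}is$ lies in $W^{1,q}$. From $\partial_2h=\partial_1h\,R$ we get $\Delta h=\partial_1h\,(\partial_2R-R\partial_1R)$, and hence $W_+(M)=W_-(R)$.

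The differential $dh$ maps $TS^2$ complex linearly to the line bundle $\{y\in\Hq:My=yR\}$. This bundle has degree $\deg M-\deg R$: it is a Hopf bundle in each variable, and the signs are fixed by the example $h=e$. Thus
\begin{equation}\label{deg}
\deg M-\deg R=2+b,\qquad W_+(M)\geq-4\pi\deg R=4\pi(2+b-\deg M).
\end{equation}

\emph{Part (c).} Rotate so that a given axis point is $i$. Put $\gamma=e^{i\pi/p}$ and choose $\zeta$ so that the rotation is $\zeta\mapsto\gamma^2\zeta$. Here $M=-N$ equals $-i$ at $\zeta=0$. So $h-h(0)$ has leading term $\bar\zeta^ny$ with $n\geq1$ and $y\in\Hq\setminus0$. Symmetry gives $\gamma^{-2n-1}y=y\gamma^{-1}$, and therefore
\begin{equation}\label{cos}
\cos\frac{(2n+1)\pi}p=\cos\frac\pi p .
\end{equation}
So $n\equiv0$ or $-1$ modulo $p$, and $dh$ vanishes to order at least $p-2$. By \eqref{E} and \eqref{deg},
\[
W(f)=4\pi+W_+(-N)\geq4\pi(4+b)\geq E .
\]

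\emph{Part (a).} Equation \eqref{dirac} says $\partial_2\lambda+x\partial_1\lambda=O(|\lambda|)$. Writing $x=a^{-1}ia$ locally, a nonzero solution is thus $\lambda=a^{-1}\bar\zeta^ns$. So $N=\lambda^{-1}x\lambda=s^{-1}is$ lies in $W^{1,q}$.

To compute $W_+(N)$, use an orthonormal frame and put $\eta_j=(\partial_j\lambda)\lambda^{-1}$, with tangential parts $\eta_j^T$. Equation \eqref{dirac} becomes $e_2-\eta_1+x\eta_2=Ue_2$, and then
\[
\partial_2N+N\partial_1N=2\lambda^{-1}(e_2-\eta_1^T+x\eta_2^T)\lambda=2U\lambda^{-1}e_2\lambda .
\]
Hence $W_+(N)=\int U^2$. The primitive of $\bar\lambda\,de\,\lambda$ has $M=N$, $R=-N$ and $b=2r$, where $r$ counts the zeros of $\lambda$ with multiplicity. So $\deg N=1+r$, and (a) follows from $W_+(N)\geq4\pi\deg N$.

\emph{Part (b).} Elements of $K$ that are independent over $\F$ are independent over $\Hq$. Indeed, in a shortest relation with one coefficient equal to $1$, all coefficients commute with $\Gamma$. Let $Z$ be a two-dimensional quaternionic subspace of $K\Hq$. At each point its nonzero elements have exactly two vanishing orders $n_0<n_1$.

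The elements of order $n_1$ form a point of the projective line of $Z$, a four-sphere. Away from the finitely many common zeros this point depends on $x$ in a locally $W^{1,q}$ way. It is then H\"older with exponent above $1/2$, and its image has measure zero. So $Z$ has a basis $\lambda,\varphi$ in which $\lambda$ has order $n_0$ everywhere.

By the local form of solutions, $h=\lambda^{-1}\varphi$ lies in $W^{1,q}$, and $dh$ has order $n_1-n_0-1$. It solves \eqref{anti}. Using $\deg N=1+\sum n_0$ and \eqref{deg},
\[
\int U^2=4\pi\deg N+W_+(-N)\geq4\pi\Big(4+\sum_x(n_0+n_1-1)\Big).
\]

At the axis point $i$ consider the operator $(T\chi)(x)=\gamma^{-1}\chi(\gamma x\gamma^{-1})$. It is right $\Hq$-linear and equals right multiplication by $\gamma^{-1}$ on $K$. So $T+T^{-1}=2\cos(\pi/p)$ on $K\Hq$. On a leading term $\bar\zeta^ny$ it acts as left multiplication by $\gamma^{-2n-1}$, and \eqref{cos} holds again. Thus $n_1\geq p-1$ and $\int U^2\geq E$.

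If $\dim K\geq3$, choose $Z$ vanishing at a point off the axes. That point adds at least $2$ to the sum.

\section{Perturbing the potential}\label{B}

\begin{lemma}\label{orth}
Let $U$ be smooth and let $\lambda\neq0$, $\varphi$ be symmetric solutions of \eqref{dirac}. We allow $\varphi$ to be singular on one orbit of zeros of $\lambda$, with $\varphi=O(|\zeta|^{-1})$ and $d\varphi=O(|\zeta|^{-2})$. If $G$ is not cyclic, this orbit must consist of axis points. If $\langle\lambda,\varphi\rangle\equiv0$, then $\varphi\in\lambda\Hq$.
\end{lemma}

\begin{proof}
Let $df=\bar\lambda\,de\,\lambda$. The map $h=\lambda^{-1}\varphi$ takes values in $\R^3$ and solves \eqref{anti}. So $dh$ is tangential to $f$, conformal and orientation reversing, while $\Delta h$ and $\Delta f$ are normal. It follows that $\Xi=(f_\zeta\cdot h_\zeta)\,d\zeta^2$ is an invariant holomorphic quadratic differential, with $|\Xi|$ proportional to $|df||dh|$.

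At a zero of $\lambda$ of order $n\geq1$ we have $\Xi=O(|\zeta|^{n-1})$. On the singular orbit we have $\Xi=O(|\zeta|^{n-2})$. So $\Xi$ descends to the sphere $S^2/G$ with at most simple poles, located at the images of the axis points and of the singular orbit. These are at most three points. Hence $\Xi=0$ and $h$ is constant.
\end{proof}

\emph{Prescribing a Hermitian form.} Let $U$ be smooth and $\dim K=2$. We claim that every Hermitian form on $K$ equals $\chi\mapsto\int u|\chi|^2$ for some smooth invariant $u$. Otherwise a nonzero dual form annihilates all of these. Diagonalizing it, we find a basis of $K$ with $c_1|\chi_1|^2+c_2|\chi_2|^2\equiv0$ and $(c_1,c_2)\neq0$. After rescaling, $|\chi_1|\equiv|\chi_2|$, so $\langle\chi_1+\chi_2,\chi_1-\chi_2\rangle\equiv0$. By Lemma \ref{orth} the basis is dependent over $\Hq$, contrary to Appendix \ref{A}.

\emph{Removing zeros.} Let $U$ be smooth with $\mu_1(U)=0$ and $\int U^2<E$. Let $\lambda$ span $K$, and suppose that $\lambda(y)=0$. If $G$ is not cyclic, then $y$ is an axis point by Lemma \ref{plu}(a). Let $\Hq_y$ be the space of possible values of symmetric spinors at $y$. It has real dimension $2$ at an axis point and $4$ elsewhere.

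A variation $u$ of the potential keeps $\mu_1=0$ to first order if $\int u|\lambda|^2=0$. It changes $\lambda(y)$ by $\mathcal G(u\lambda)(y)$, where $\mathcal G$ inverts $\D-U$ on the orthogonal complement of $K$ in $\Hs$. We claim that these changes fill $\Hq_y$.

Suppose that a nonzero $v\in\Hq_y$ is orthogonal to all of them. Take the symmetric sum of point masses on the orbit of $y$ with value $v$ at $y$. It is orthogonal to $K$, since $\lambda(y)=0$. Its image $\varphi$ under $\mathcal G$ is a singular solution with the growth allowed in Lemma \ref{orth}. We have $\int u\langle\lambda,\varphi\rangle=0$ for all the above $u$, so $\langle\lambda,\varphi-c\lambda\rangle\equiv0$ for some real $c$. The lemma then makes $\varphi$ smooth, which is false. This proves the claim.

Now take the path $U_t$ in the proof of Lemma \ref{conn}, whose endpoint spinors have no zeros. Perturb it, away from the endpoints, in a finite-dimensional family, adding constants to keep $\mu_1=0$. By the claim and compactness, the family can be chosen so that evaluation at the axis points is a submersion at its zeros. Since $1<2$, Sard's theorem gives a nearby path without zeros at axis points. The remaining zeros $(t,y)$ form a compact set away from the axes. Since $1+2<4$, a second perturbation removes them.

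\section{Properties of the Platonic surfaces}\label{C}

We prove Proposition \ref{plat}. The key identity, a form of Schwarz's hypergeometric equation, is
\begin{equation}\label{hess}
\Hess T_k=w\,\frac{dT_k^2}{T_k}-w_k\sum_j\frac{dT_j^2}{T_j}.
\end{equation}

To prove it, write $\Hess T_k=\sum\rho_j\,dT_j^2/T_j$ with rational functions $\rho_j$ on $\C P^1$. Their poles can lie only at axis points. Near a line $F_j=0$, the functions $F_j$ and $T_l$ with $l\neq j$ are coordinates on $\C^2$. The pencil is invariant under the complex reflection of order $p_j$ fixing this line, which is a scalar multiple of an element of $\Gamma$. So $\Hess T_k$ is a holomorphic combination of $F_j^{p_j-2}dF_j^2$, $dT_jdT_l$ and $dT_l^2$. These in turn are holomorphic combinations of the three forms $dT_i^2/T_i$. Thus the $\rho_j$ are constants. The leading term along $F_k=0$ gives $\rho_k=1-1/p_k=w-w_k$. Euler's identity gives $\sum\rho_jT_j=wT_k$, so $\rho_j=-w_k$ for $j\neq k$.

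If $\sum w_jc_j=0$, then \eqref{hess} gives $\Hess\sum c_jT_j=w\sum c_j\,dT_j^2/T_j$. Hence
\[
\det\Hess\sum c_jT_j=\Omega\,(c_2c_3T_1+c_3c_1T_2+c_1c_2T_3),
\]
where $\Omega$ is a fixed nonzero multiple of $\prod F_j^{p_j-2}$. By Euler's identity again, $\det(u,u')$ is this determinant for $c=a$, divided by $m-1$. Polarizing and using \eqref{gram}, we obtain, up to nonzero constants,
\begin{equation}\label{dets}
\det(u,u')=\Omega\ell,\qquad\det(v,v')=\Omega\ell^*,\qquad\det(u,v')+\det(v,u')=0 .
\end{equation}
Here $\ell=\sum T_j/a_j$ and $\ell^*=\sum T_j/\bar a_j$.

By \eqref{gram} the $a_j$ are the vertices of a triangle with $0$ in its interior, and so are the $1/a_j$. Therefore $\ell$ and $\ell^*$ are independent. Moreover $\ell$ and $\sum a_jT_j$ have simple zeros, so $u$ never vanishes.

Formula \eqref{phi} is unchanged by a change of coordinate, or by multiplying $u$ and $v$ by the same function. So $\Phi$ commutes with $G$. Rescale locally so that $\det(u,u')=1$. Then $u''=\rho u$ for some function $\rho$, and we can write $v=\alpha u+\beta u'$. The last equation in \eqref{dets} says $\beta'=-2\alpha$, and
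\[
\Phi=(\alpha'+\rho\beta)u^2+\beta'uu'-\beta u'^2 .
\]
Differentiating shows that $\Phi'$ is a multiple of $u^2$, hence a null vector. The discriminant of $\Phi$ is $-4\det(v,v')$. In the original normalization this means
\begin{equation}\label{norm}
\Phi\cdot\Phi=\text{const}\cdot\ell^*/\ell,\qquad\text{const}\neq0 .
\end{equation}

Up to a constant, $uv'-u'v$ does not depend on the basis of the pencil. In a basis containing $T_j$ it is divisible by $F_j^{p_j-2}$. So the factor $\Omega$ cancels in \eqref{phi}. With \eqref{norm}, the poles of $\Phi$ are exactly the $m$ zeros of $\ell$, and they are simple. Since $u$ has degree $m-1$ and no zeros, counting degrees gives
\[
d\Phi=c\,u^2\ell^{-2}dz
\]
for a constant $c\neq0$. Thus $\Phi$ is an immersion.

Place an axis point at $z=0$. There $u$ is an eigen-covector of the stabilizer. It does not vanish on $(1,0)$, by Euler's identity, so it is a multiple of the first coordinate. A rotation by any angle $\phi$ about the axis multiplies both $z$ and $u^2$ by $e^{i\phi}$. So $dX_\theta$ at this point commutes with all such rotations. Hence $\nu(x)=x$ there, and the value of the spinor commutes with the stabilizer. Every element of $G$ fixes an axis point, so the spinor is symmetric.

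Finally, symmetry gives $\Phi(x)=h_jx$ on $O_j$. There $T_j=0$ and $T_k=-T_l$, so by \eqref{norm}
\[
h_j^2=\text{const}\cdot\frac{1/\bar a_k-1/\bar a_l}{1/a_k-1/a_l}.
\]
The sides of a triangle have different directions. So the three $h_j^2$ are distinct and have the same nonzero modulus, and no ratio $h_j/h_k$ with $j\neq k$ is real.

\section{Concentrating spheres}\label{Dd}

We prove Lemma \ref{bub}, working with symmetric spinors. The operator $\D-V:W^{1,4/3}\to L^{4/3}$ is invertible, and $W^{1,4/3}\subset L^4$. Convergence of potentials in $L^2$ therefore gives convergence of these operators in norm. For small $\delta$, all operators on the segment from $V$ to $V_\delta$ are invertible, with uniformly bounded inverses. This proves the first assertion.

The eigenvalues of $\D-V_\delta-tB_\delta$ decrease strictly in $t$. By the Birman--Schwinger principle they cross zero exactly when $1/t$ is an eigenvalue of
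\[
\mathcal K_\delta=B_\delta^{1/2}(\D-V_\delta)^{-1}B_\delta^{1/2},
\]
with the same multiplicity. So we must show that $\mathcal K_\delta$ has exactly two eigenvalues above $1/c$, and none equal to $1/c$.

The integral kernel of $\D^{-1}$ is $O(1/\mathrm{dist})$, so $\D^{-1}$ maps $L^{4/3}$ to $L^4$ and $L^4$ to $L^\infty$. Also $B_\delta^{1/2}$ is bounded in $L^4$ and tends to zero in $L^2$. Hence
\[
\mathcal K_\delta-B_\delta^{1/2}\D^{-1}B_\delta^{1/2}=B_\delta^{1/2}\D^{-1}V_\delta(\D-V_\delta)^{-1}B_\delta^{1/2}
\]
tends to zero in norm on $L^2$.

Let $B_o$ be the summand of $B_\delta$ at $o\in O$. Choose small disjoint discs around the points of $O$, permuted by $G$. Replacing $B_\delta^{1/2}$ by $B_o^{1/2}$ on each disc and by $0$ elsewhere makes an error tending to zero in $L^4$. The terms coupling different discs tend to zero too, since the kernel is bounded there. So, up to errors tending to zero in norm, we are left with $B_o^{1/2}\D^{-1}B_o^{1/2}$, acting on spinors symmetric under the stabilizer of one point $o$.

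Now $B_o$ is the conformal factor of $z\mapsto z/\delta$, and this map commutes with the stabilizer. By conformal covariance of the Dirac operator, our operator is unitarily equivalent to $\D^{-1}$ on the same space. There the eigenvalue $1$ has the eigenspace $\R+\R o$, of real dimension two. All other eigenvalues are at most $1/2$. Since $1/2<1/c<1$, the lemma follows.

\end{document}
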